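\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\NN}{{\N^{\N}}}
\newcommand{\cN}{\overline{\N}}
\newcommand{\BoxN}{\square\cN^{\N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\w}{\omega}
\newcommand{\x}{\times}
\newcommand{\sbst}{\subseteq}
\newcommand{\as}{\subseteq^*}
\newcommand{\sm}{\setminus}
\newcommand{\rest}{\restriction}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
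\newtheorem{defn}[thm]{Definition}

\title[On a problem of Tietze]{Scales, boxes, and a problem of Tietze}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Box Product Problem asks whether the box product of countably many
real lines, or just of countably many convergent sequences, is normal.
Rudin proved in 1972 that the Continuum Hypothesis gives a positive
answer. We prove that a negative answer is consistent, so that the problem
is independent of ZFC. The proof uses scales, as did
Tsaban and Zdomskyy for covering properties, but ours are indexed by subsets
of $\w_1\x\w_2$. Such a scale is added by a ccc forcing notion.

In the resulting model, no box product of infinitely many nondiscrete
metrizable spaces is normal. The continuum can be $\aleph_3$, which is the
least possible value.
\end{abstract}

\maketitle

\section{Introduction and summary}

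The \emph{box topology} on a Cartesian product is generated by all products
of open sets. A question usually attributed to Tietze asks whether the box
product of countably many copies of $\R$ is normal. The basic case of this
question is the one where each factor is the convergent sequence
$\cN=\N\cup\{\infty\}$. We denote this box product by $\BoxN$; it is often
written $\square(\w+1)^\w$. The \emph{Box Product Problem} asks whether
$\BoxN$ is normal, and whether it is paracompact. Both answers are known to
be consistently positive. We prove the following.

\begin{thm}\label{main}
There is a ccc forcing notion which forces that $\BoxN$ is not normal.
\end{thm}

Our construction shares a feature with the method of Tsaban and Zdomskyy
\cite[Section 2]{SFH}, which builds on \cite{BaSh, BaTs}. They place a scale
inside $\cN^\N$ and use the fact that a continuous function cannot tell a
very large value from $\infty$. At the coordinates where a member of the
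scale is large, the function is therefore governed by a fixed countable set.
It suffices that these coordinates form a suitable infinite set.

We build a scale generically, with a similar behavior. To place a large value
at a coordinate $n$, we first leave that coordinate looking like $\infty$.
The values at $n$ of the functions to be dominated are then decided by a
lower part of the scale, and only afterwards is the large value inserted.
The main work is to show that every function in the extension can be decided
in this way.

In Section \ref{plank} we find two families of subsets of $\w_1\x\w_2$ which
cannot be separated, in a combinatorial sense. In Section \ref{problem} we
review the earlier results on the problem, describe the required scale, and
deduce Theorem \ref{main} from its existence.

The forcing notion is defined in Section \ref{forcing}, and its main
property is proved in Section \ref{levels}. In Section \ref{other} we treat
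other factors and compute the cardinals $\fb$, $\fd$, and $\fc$ in the model.
The proof of Theorem \ref{main} assumes only the basics of forcing.

\section{Boxes and quadrants}\label{plank}

\subsection{Neighborhoods in the box product}
For $f,g\in\cN^\N$, let $[f<g]=\{n : f(n)<g(n)\}$, and similarly for other
relations. We write $A\as B$ if $A\sm B$ is finite.

For $f\in\cN^\N$ and $a\in\NN$, consider the following requirement on
$g\in\cN^\N$ at a coordinate $n$:
\begin{equation}\label{near}
g(n)=f(n),\quad\text{or}\quad f(n)=\infty\text{ and }a(n)<g(n).
\end{equation}
Let $U(f,a)$ be the set of all $g$ satisfying \eqref{near} for all $n$, and
$U^*(f,a)$ the set of all $g$ satisfying it for all but finitely many $n$.
The sets $U(f,a)$ form a neighborhood base at $f$ in $\BoxN$.
The following lemma is standard (cf.\ \cite{Kunen}).

\begin{lem}\label{tube}
If an open set $O\sbst\BoxN$ contains all finite modifications of $f$, then
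$U^*(f,a)\sbst O$ for some $a\in\NN$.
\end{lem}
\begin{proof}
For each $m$, the space $\cN^m$ is compact. By the Tube Lemma, there is
$a_m\in\NN$ such that $O$ contains each $g$ which satisfies \eqref{near},
with $a_m$ in place of $a$, for all $n\ge m$.
Take $a(n)=\max\{a_m(n) : m\le n\}$.
\end{proof}

\subsection{The plank}
Let $\Pi=\w_1\x\w_2$, ordered coordinatewise. We write $p<q$ if $p\le q$ and
$p\neq q$. This order is well-founded, and each countable subset of $\Pi$ has
a strict upper bound. Each sequence in $\Pi$ has a nondecreasing
subsequence, and therefore each subset of $\Pi$ has only finitely many
minimal elements.

\begin{defn}
The \emph{quadrant} of $p\in\Pi$ is $Q_p=\{\tau\in\Pi : p\le\tau\}$.
\emph{Row} $\eta$ is the set $\{\eta\}\x\w_2$.
Let $\cZ$ be the family of all subsets of $\Pi$ which are disjoint from some
quadrant.
\end{defn}

Fix a function $\pi:\w_2\to\w_1$ taking each value on an unbounded set.

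\begin{defn}
A \emph{staircase} is a set $\bigcup_{\xi<\w_1}\{\eta_\xi\}\x T_\xi$ such
that:
\be
\item $(\eta_\xi : \xi<\w_1)$ is a strictly increasing continuous sequence in
$\w_1$, and $\eta_0=0$;
\item each $T_\xi\sbst\w_2$ has a largest element, and
$\eta_{\xi+1}=\pi(\max T_\xi)$.
\ee
Let $\cB$ be the family of all staircases, and $\cA$ the family of all
subsets of $\Pi$ meeting only countably many rows.
\end{defn}

Each staircase is contained in $\w_1\x\delta$ for some $\delta<\w_2$.
Thus, $\cA$ and $\cB$ are disjoint subfamilies of $\cZ$.

\begin{lem}\label{nextrow}
Let $y\in\cB$ and $\eta<\w_1$. The least $\eta'\ge\eta$ such that $y$ meets
row $\eta'$ is determined by $y\cap(\eta\x\w_2)$.
\end{lem}
\begin{proof}
Write $\eta'=\eta_\xi$. The sequence $((\eta_\zeta,T_\zeta) : \zeta<\xi)$ can
be read from $y\cap(\eta\x\w_2)$, and it determines $\eta_\xi$.
\end{proof}

\subsection{The two families cannot be separated}
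The next lemma is a Baire category argument in $P(\w_2)$.

\begin{lem}\label{baire}
Assume that $c:P(\w_2)\to\Pi$, $\eta<\w_1$, and $\alpha<\w_2$. There are
$p\in\Pi$ and a set $T\sbst[\alpha,\w_2)$ with a largest element, such that:
\be
\item $\pi(\max T)$ is greater than $\eta$ and than the first coordinate of
$p$;
\item whenever $\max T<\beta<\w_2$, there is $C\sbst\w_2$ with
$C\cap\beta=T$ and $c(C)=p$.
\ee
\end{lem}
\begin{proof}
Assume otherwise, and enumerate $\Pi=\{p_i : i<\w_2\}$. By induction on
$i<\w_2$, choose $\gamma_i<\beta_i<\w_2$ as follows. Take
$\gamma_i\ge\alpha$ such that $\gamma_i\ge\beta_j$ for all $j<i$, and such
that $p_i$ and $T_i=\{\gamma_j : j\le i\}$ satisfy (1). Let $\beta_i$ witness
the failure of (2) for $p_i$ and $T_i$.

Let $C=\{\gamma_i : i<\w_2\}$, and take $i$ with $c(C)=p_i$.
Then $C\cap\beta_i=T_i$, contrary to the choice of $\beta_i$.
\end{proof}

\begin{thm}\label{insep}
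For each function $F:\cA\cup\cB\to\Pi$, there are $x\in\cA$ and $y\in\cB$
such that
$$y\sm x\sbst Q_{F(x)}\quad\text{and}\quad x\sm y\sbst Q_{F(y)}.$$
\end{thm}
\begin{proof}
We construct a staircase $y=\bigcup_{\xi<\w_1}\{\eta_\xi\}\x T_\xi$ and
points $p_\xi\in\Pi$, by induction on $\xi$. At step $\xi$, the ordinal
$\eta_\xi$ is dictated by the definition of a staircase. Let
$y_\xi=\bigcup_{\zeta<\xi}\{\eta_\zeta\}\x T_\zeta$, and let $\alpha$ bound
the second coordinates of the points $p_\zeta$, $\zeta<\xi$. Obtain $p_\xi$
and $T_\xi$ by applying Lemma \ref{baire} to $\eta_\xi$, $\alpha$, and
$$c(C)=F\big(y_\xi\cup(\{\eta_\xi\}\x C)\big).$$
The construction guarantees that $y\sm y_{\xi+1}\sbst Q_{p_\xi}$ for all
$\xi$.

Write $F(y)=(\eta,\beta_0)$. Take $\xi$ with $\eta_\xi\ge\eta$, and
$\beta\ge\beta_0$ with $\beta>\max T_\xi$. There is $C$ such that
$C\cap\beta=T_\xi$ and the set $x=y_\xi\cup(\{\eta_\xi\}\x C)$ satisfies
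$F(x)=p_\xi$. Then
\begin{align*}
y\sm x &= y\sm y_{\xi+1}\sbst Q_{F(x)},\\
x\sm y &= \{\eta_\xi\}\x(C\sm\beta)\sbst Q_{F(y)}.\qedhere
\end{align*}
\end{proof}

\section{A problem of Tietze}\label{problem}

\subsection{History}
The box topology goes back to Tietze's 1923 paper \cite{Tietze}. Accounts of
the normality problem, and of A.~H.~Stone's version of it for metrizable
factors, are given in \cite{Williams, RW}.

Recall that $\fb$ and $\fd$ are the least cardinalities of an unbounded and
of a cofinal subset of $\NN$ under eventual domination, and that
$\fc=2^{\aleph_0}$.

\begin{thm}\label{known}\mbox{}
\be
\item (Rudin \cite{Rudin}) Under the Continuum Hypothesis, each box product
of countably many locally compact, $\sigma$-compact metrizable spaces is
paracompact.
\item (van Douwen \cite{vD80}) If $\fb=\fd$, then $\BoxN$ is paracompact.
\item (Roitman \cite{Roitman}) If $\fd=\fc$, then $\BoxN$ is paracompact.
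\ee
\end{thm}

Roitman later isolated a combinatorial principle $\Delta$, which follows from
each of these hypotheses and implies that $\BoxN$ is paracompact (see
\cite{RW}). Barriga-Acosta and Gartside \cite{BG} proved that $\Delta$ is
equivalent to the monotone normality of the quotient of $\BoxN$ modulo finite
modifications, and studied which spaces embed in this quotient.
Barriga-Acosta, Brian, and Dow \cite{BBD} established $\Delta$ in further
forcing extensions. To our knowledge, no model was known in which even
$\Delta$ fails.

The known negative results use a larger factor or more factors. For example,
van Douwen \cite{vD75} proved that the product of $\BoxN$ with the
irrationals is not normal, and Lawrence \cite{Lawrence} proved that the box
product of $\aleph_1$ convergent sequences is not normal.

\subsection{Scales on the plank}
In the remainder of the paper, $\cZ$, $\cA$, and $\cB$ always denote the
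families computed in the ground model. The following theorem provides a
scale $\{f_z : z\in\cZ\}$ in which the position of $z\sm z'$ in the plank
measures the growth of $f_z$ on the set $[f_z<f_{z'}]$.

\begin{thm}\label{scale}
There are a ccc forcing notion $\bbP$, names $\dot f_z$ ($z\in\cZ$) for
elements of $\cN^\N$, and names $\dot e_q$ ($q\in\Pi$) for elements of $\NN$,
with the following properties.
\be
\item For each name $\dot a$ for an element of $\NN$, there is $p\in\Pi$ such
that for all $z,z'\in\cZ$ with $z\sm z'\sbst Q_p$,
$$\Vdash\ [\dot f_z<\dot f_{z'}]\as[\dot a<\dot f_z].$$
\item For all $q\in\Pi$ and $z,z'\in\cZ$ with $z\sm z'\not\sbst Q_q$,
$$\Vdash\ [\dot f_z<\dot e_q]\cap[\dot f_{z'}=\infty]\text{ is infinite}.$$
\ee
\end{thm}

Theorem \ref{scale} is proved in Sections \ref{forcing} and \ref{levels}.
It is related to Hechler's theorem \cite{Hechler}, by which $\Pi$ can be
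forced to embed cofinally in $\NN$. Here, the differences between the members
of the scale must be controlled as well.

\subsection{A solution of the Box Product Problem}

\begin{proof}[Proof of Theorem \ref{main}]
Force with $\bbP$. Cardinals and cofinalities are preserved. In the
extension, let $A$ be the set of all finite modifications of the functions
$f_x$, $x\in\cA$, and let $B$ be the set of all finite modifications of the
functions $f_y$, $y\in\cB$.

\begin{lem}
The closures of $A$ and $B$ in $\BoxN$ are disjoint.
\end{lem}
\begin{proof}
Assume that $f$ belongs to both closures. Say that $z\in\cZ$ is
\emph{$q$-close} if $f_z\in U^*(f,e_q)$. For all $q,q'\in\Pi$, each of the
families $\cA$ and $\cB$ has a member which is both $q$-close and $q'$-close.

Any two $q$-close sets $z,z'$ agree outside $Q_q$. Indeed, for all large $n$,
if $f_z(n)<e_q(n)$, then $f_z(n)=f(n)=f_{z'}(n)$. By Theorem
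\ref{scale}(2), $z\sm z'\sbst Q_q$. Symmetrically, $z'\sm z\sbst Q_q$.
It follows that there is a set $Z\sbst\Pi$, possibly not in the ground model,
such that for each $q$, all $q$-close sets agree with $Z$ outside $Q_q$.

Suppose that $Z$ meets uncountably many rows. Then so does
$Z\cap(\w_1\x\delta)$, for some $\delta<\w_2$. Thus, no member of $\cA$ is
$(0,\delta)$-close, a contradiction.

Consequently, $Z\sbst\eta\x\w_2$ for some $\eta<\w_1$. Take an
$(\eta,0)$-close $y\in\cB$, and let $\eta'\ge\eta$ be least such that $y$
meets row $\eta'$. Take an $(\eta'+1,0)$-close $y'\in\cB$. Both $y$ and $y'$
agree with $Z$ on $\eta\x\w_2$. By Lemma \ref{nextrow}, $y'$ meets row
$\eta'$. Then $Z$ meets this row, a contradiction.
\end{proof}

It remains to show that $A$ and $B$ have no disjoint open neighborhoods.
Assume that a condition $r$ forces that $\dot O_A$ and $\dot O_B$ are such
neighborhoods. Work in the ground model. By Lemma \ref{tube}, for each
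$z\in\cA\cup\cB$ there is a name $\dot a_z$ for an element of $\NN$ such that
$r$ forces the following:
\be
\item[(a)] $U^*(\dot f_z,\dot a_z)$ is contained in $\dot O_A$ if
$z\in\cA$, and in $\dot O_B$ if $z\in\cB$;
\item[(b)] $\dot f_z(n)\le\dot a_z(n)$ whenever $\dot f_z(n)<\infty$.
\ee
Let $F(z)\in\Pi$ be the point provided by Theorem \ref{scale}(1) for
$\dot a_z$. Take $x$ and $y$ as in Theorem \ref{insep}.

In an extension by a generic filter containing $r$, let $g=\min\{f_x,f_y\}$,
taken pointwise. As $y\sm x\sbst Q_{F(x)}$, all but finitely many $n$ with
$g(n)\neq f_x(n)$ satisfy
$$a_x(n)<f_y(n)=g(n)<f_x(n).$$
By (b), $f_x(n)=\infty$ for these $n$. Thus, $g\in U^*(f_x,a_x)\sbst O_A$.
The same argument, with $x$ and $y$ interchanged, shows that $g\in O_B$.
This is a contradiction.
\end{proof}

\section{Forcing a scale}\label{forcing}

\subsection{Windows, signals, and rules}
We think of $\N$ as time. A \emph{window} is an interval $[n,v]$ in $\N$,
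where $n\le v$. The equality $f_z(n)=v$ will be represented by the window
$[n,v]$. \emph{Signals} will keep windows short, and \emph{rules} will make
them long.

For each $z\in\cZ$, fix $\aleph_1$ many \emph{window variables} $i$ of
\emph{type} $z(i)=z$. For each $q\in\Pi$, fix $\aleph_1$ many \emph{signal
variables} $b$ of \emph{level} $\lev(b)=q$. All of these variables are
distinct.

\begin{defn}
States and rules are generated by the following clauses.
\be
\item A \emph{state} $r$ consists of a \emph{length} $\ell_r\in\N$, finitely
many variables together with their values, and finitely many rules.
The value $r(i)$ of a window variable is a set of windows contained in
$[0,\ell_r)$. The value $r(b)$ of a signal variable is a subset of
$[0,\ell_r)$.
\item A \emph{rule} is a pair $\rho=(q,(H_n)_{n\in\N})$, where $q\in\Pi$ and
each $H_n$ is a countable set of states. Its \emph{level} is $\lev(\rho)=q$,
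and the elements of $H_n$ are its \emph{$n$-targets}.
\ee
\end{defn}

The variables and rules of a state are its \emph{members}. A \emph{signal} of
$r$ is a pair $(b,k)$ with $k\in r(b)$. It has time $k$ and level $\lev(b)$.

The \emph{support} of a rule is the union of the supports of its targets. The
support $\supp(r)$ of a state consists of its members and of the elements of
the supports of its rules. All supports are countable.

A state $s$ \emph{continues} $r$ if $\ell_r\le\ell_s$, each member of $r$ is
a member of $s$, and the values in $r$ are the restrictions to $[0,\ell_r)$
of the values in $s$. To \emph{pad} a state is to increase its length without
changing anything else. We write $s\rest E$ for the state obtained from $s$
by deleting the members which are not in $E$. States of equal length which
agree on their common variables have a \emph{union}, defined in the obvious
way.

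\begin{defn}\label{order}
The relation $s\le r$ ($s$ \emph{extends} $r$) is defined by recursion on the
set-theoretic rank of $r$. It holds if $s$ continues $r$, and each window
$I=[n,v]$ with $v\ge\ell_r$, which belongs to $s(i)$ for some variable $i$ of
$r$, has an \emph{$r$-witness}. This is a point $\tau\in\Pi$ such that:
\be
\item[(W1)] For each window variable $i$ of $r$: $I\in s(i)$ if and only if
$\tau\in z(i)$.
\item[(W2)] For each signal variable $b$ of $r$: if $s(b)\cap I\neq\emptyset$,
then $\lev(b)\le\tau$.
\item[(W3)] Each rule of $r$ of level $\le\tau$ has an $n$-target $t$ such
that $\ell_t\le v$ and $s\le t$.
\ee
We write $s\le_q r$ if, in addition, the witnesses can be chosen $<q$, and
each signal of $s$ which is not a signal of $r$ has level $\le q$.

A state \emph{meets $\rho$ at $n$} if it extends an $n$-target of $\rho$.
\end{defn}

Clearly, if $q\le q'$ and $s\le_q r$, then $s\le_{q'}r$.

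\begin{lem}\label{basic}\mbox{}
\be
\item The relations $\le$ and $\le_q$ are transitive.
\item If $s$ continues $r$ and $s(i)=r(i)$ for all window variables $i$ of
$r$, then $s\le r$.
\item Assume that $s\le r$, and fix witnesses for that. Let $E$ contain the
members of $r$, and the support of each rule of $r$ whose level is $\le$ one
of these witnesses. Then $s\rest E\le r$, with the same witnesses. In
particular, this holds if $\supp(r)\sbst E$.
\item Assume that $s$ continues $r$ and $\ell_s=\ell_r+1$. Assume that for
each window $[n,\ell_r]$ belonging to $s(i)$ for some variable $i$ of $r$,
there is $\tau$ satisfying \textup{(W1)} and \textup{(W2)}, such that $r$
meets at $n$ each of its rules of level $\le\tau$. Then $s\le r$, and these
points $\tau$ are witnesses.
\ee
\end{lem}
\begin{proof}
(1) Let $s'\le s\le r$, and use induction on the rank of $r$. A window ending
in $[\ell_r,\ell_s)$ keeps its $r$-witness, since (W3) is preserved by the
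induction hypothesis. For a window ending later, each $s$-witness is an
$r$-witness. The assertion for $\le_q$ follows.

(2) No window needs a witness.

(3) Use induction on the rank of $r$. Conditions (W1) and (W2) involve only
members of $r$. Each target $t$ needed in (W3) has $\supp(t)\sbst E$, and thus
$s\rest E\le t$.

(4) We show, by induction on the rank of $t$, that $r\le t$ implies $s\le t$.
By the induction hypothesis, windows ending before $\ell_r$ keep their
$t$-witnesses. For a window $[n,\ell_r]$, use the given $\tau$. A rule of $t$
of level $\le\tau$ is a rule of $r$, so it has an $n$-target $t'$ with
$r\le t'$. Then $\ell_{t'}\le\ell_r$, and $s\le t'$ by the induction
hypothesis. Finally, take $t=r$.
\end{proof}

\subsection{Admissible rules}
A rule of level $q$ will be allowed if it can always be met using only the
part of the plank below $q$.

\begin{defn}
We define admissibility by recursion on $q\in\Pi$. A \emph{$q$-state} is a
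state whose rules are all admissible and of level $<q$. (Its variables are
unrestricted.) A rule $\rho$ of level $q$ is \emph{admissible} if:
\be
\item all targets of $\rho$ are $q$-states;
\item for each $q$-state $r$ and each $n$, there is a $q$-state $s\le_q r$
which meets $\rho$ at $n$.
\ee
Let $\bbP$ consist of the states whose rules are all admissible, ordered by
$\le$.
\end{defn}

By induction on the level, the admissible rules form a set, of cardinality at
most $2^{\aleph_2}$. Each rule in the support of an admissible rule $\rho$ is
admissible and has level $<\lev(\rho)$.

A \emph{renaming} is a permutation of the variables which preserves their
kinds, types, and levels. Renamings act on states and rules. They preserve
the relations $\le$ and $\le_q$ and their witnesses, and hence, by induction
on the level, they preserve admissibility.

\begin{lem}\label{ccc}
$\bbP$ is ccc.
\end{lem}
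\begin{proof}
By the $\Delta$-system Lemma, each uncountable subset of $\bbP$ contains two
states of equal length which agree on their common variables. By Lemma
\ref{basic}(2), their union extends both.
\end{proof}

\begin{lem}\label{meet}
For all $r\in\bbP$, $q\in\Pi$, and $k\in\N$, there is $s\le_q r$ in $\bbP$
which meets each of its own rules of level $\le q$ at all $n\le k$.
\end{lem}
\begin{proof}
First consider one rule $\rho$ of $r$, of level $q'\le q$, and one number $n$.
Delete from $r$ the rules whose level is not $<q'$, to obtain a $q'$-state
$r^-$. Take a $q'$-state $s^-\le_{q'}r^-$ meeting $\rho$ at $n$, and add the
deleted rules to it. The resulting state $s$ meets $\rho$ at $n$. Moreover,
$s\le_{q'}r$, because (W3) does not apply to the deleted rules when
$\tau<q'$. All new rules of $s$ have level $<q'$.

To \emph{treat} $\rho$ is to do this for $n=0,\dots,k$ in turn. As long as
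the current state has an untreated rule of level $\le q$, treat one such rule.
Each treatment introduces finitely many rules, all of level smaller than that
of the treated rule. Since $\Pi$ is well-founded, K\"onig's Lemma shows that
the process terminates. The last state is as required.
\end{proof}

The following proposition is proved in Section \ref{levels}.

\begin{prop}\label{key}
Assume that $H_n$, $n\in\N$, are countable predense subsets of $\bbP$. Then
there is $p\in\Pi$ such that the rule $(p,(H_n)_{n\in\N})$ is admissible.
\end{prop}

\subsection{The generic functions}
For each $z\in\cZ$ fix a window variable $i_z$ of type $z$, and for each
$q\in\Pi$ fix a signal variable $j_q$ of level $q$. Given a generic filter
$G$, let $W_z$ be the union of the values of $i_z$ in the elements of $G$, and
let $J_q$ be the union of the values of $j_q$. Define
\begin{align*}
f_z(n) &= \min\{v : [n,v]\in W_z\},\quad\text{where }\min\emptyset=\infty;\\
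e_q(n) &= \min\{k\in J_q : k\ge n\}.
\end{align*}
By Lemma \ref{basic}(2), we can always extend a condition by padding it,
adding variables or admissible rules, or adding signals at new times.
In particular, each $J_q$ is infinite, and $e_q\in\NN$.

\begin{proof}[Proof of Theorem \ref{scale}]
(1) For each $n$, the conditions $t$ forcing $\dot a(n)<\ell_t$ are dense.
Let $H_n$ be a maximal antichain consisting of such conditions. By Lemma
\ref{ccc} and Proposition \ref{key}, there is $p$ such that
$\rho=(p,(H_n)_{n\in\N})$ is admissible.

Assume that $z\sm z'\sbst Q_p$, and let $G$ be generic. Some $r\in G$ has
$i_z$, $i_{z'}$, and $\rho$ as members. Assume that $n\ge\ell_r$ and
$v=f_z(n)<f_{z'}(n)$. Then $[n,v]\in W_z\sm W_{z'}$. Take $s\le r$ in $G$
with $\ell_s>v$. By (W1), an $r$-witness for $[n,v]$ belongs to $z\sm z'$,
and is therefore $\ge p$. By (W3), $s$ extends some $t\in H_n$ with
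$\ell_t\le v$. Thus, $a(n)<v$.

(2) Fix $\tau\in z\sm z'$ with $q\not\le\tau$, and $p$ with
$z'\cap Q_p=\emptyset$. Let $r\in\bbP$. We may assume that
$i_z,i_{z'},j_q,j_\tau,j_p$ are members of $r$, and that $n=\ell_r$ is as
large as we wish. It suffices to find an extension of $r$ forcing that
$f_z(n)<e_q(n)$ and $f_{z'}(n)=\infty$.

Let $r_1$ be obtained by padding $r$ to length $n+1$ and adding the signal
$(j_\tau,n)$. By Lemma \ref{meet}, there is $r_2\le_\tau r_1$ which meets at
$n$ each of its rules of level $\le\tau$. Let $v=\ell_{r_2}$. All signals of
$r_2$ at times $\ge n$ have level $\le\tau$.

Let $r_3$ be obtained by padding $r_2$ to length $v+1$ and adding $[n,v]$ to
the value of each of its window variables whose type contains $\tau$. By
Lemma \ref{basic}(4), $r_3\le r_2$. Let $r_4$ be obtained by padding $r_3$ to
length $v+2$ and adding the signal $(j_p,v+1)$.

As $j_q$ has no signal in $[n,v]$, $r_4$ forces that $f_z(n)\le v<e_q(n)$.
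It also forces that no window $[n,v']$ belongs to $W_{z'}$. For
$v'\in\{n,v,v+1\}$, this holds by the construction. If $n<v'<v$, such a window
would have an $r_1$-witness $<\tau$, contrary to (W2) for $j_\tau$. If
$v'>v+1$, it would have an $r_4$-witness in $z'\cap Q_p$, by (W1) and (W2).
\end{proof}

\section{Every name has a level}\label{levels}

This section contains the proof of Proposition \ref{key}. Given a state $r$,
predensity provides an extension of $r$ below an element of $H_n$, but the
witnesses for this extension may be too high. We therefore apply predensity to
another state. Its rules, called \emph{guards}, guarantee that each of its
extensions can be imitated by an extension of $r$ with low witnesses.

\subsection{Choosing the level}
Let $E$ be the union of the supports of the elements of $\bigcup_n H_n$. This
is a countable set. Choose a nonempty countable set $L\sbst\Pi$, which is the
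product of a subset of $\w_1$ and a subset of $\w_2$, such that:
\be
\item[(L1)] $L$ contains the levels of all signal variables and rules in $E$.
\item[(L2)] $L$ contains the minimal elements of each finite Boolean
combination of sets $z(i)$, $i\in E$, and $Q_q$, $q\in L$.
\ee
Such a set is obtained by closing off in $\w$ steps. Since $L$ is a product,
each point of $\Pi$ having an upper bound in $L$ has a least one. We call this
bound the \emph{ceiling} of the point. The ceiling of a rule or of a signal
variable is the ceiling of its level, if it exists.

Choose $p\in\Pi$ such that $q<p$ for all $q\in L$, and
$z(i)\cap Q_p=\emptyset$ for all window variables $i\in E$. The elements of
each $H_n$ are $p$-states. Fix a $p$-state $r$ and $n_0\in\N$. We must find a
$p$-state which is $\le_p r$ and extends an element of $H_{n_0}$.

A variable in $\supp(r)$ is \emph{shared} if it belongs to $E$, and
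\emph{private} otherwise. Write
$$\supp(r)=\bigcup_k S_k\quad\text{and}\quad L=\bigcup_k L_k$$
as increasing unions of finite sets, such that $S_0$ contains the members of
$r$, and $L_k$ contains all ceilings of rules and signal variables in $S_k$.

Choose the following \emph{auxiliary} variables outside $E\cup\supp(r)$: a
signal variable $b_q$ of level $q$ for each $q\in L\cup\{p\}$, and a window
variable $c_q$ of type $Q_q\sm Q_p$ for each $q\in L$. Let
$$X_k=\{\text{shared variables in }S_k\}\cup\{b_q,c_q : q\in L_k\}\cup\{b_p\}.$$

\subsection{Shadows and guards}

\begin{defn}
A \emph{shadow} is a state $u$ whose members all belong to $S_{\ell_u}$.
It \emph{agrees} with a state $t$ of length $\ge\ell_u$ if each shared
variable of $u$ is a member of $t$, and its value in $u$ is the restriction to
$[0,\ell_u)$ of its value in $t$.

For $q\in L$, a shadow $u'$ is a \emph{$q$-move} from a shadow $u$ if:
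\be
\item[(M1)] $u'\le u$ with witnesses $<q$, and each signal of $u'$ on a
private variable is a signal of $u$ or has level $\le q$.
\item[(M2)] Each rule of $u'$ is a rule of $u$, or belongs to the support of a
rule of $u$ of level $\le q$.
\item[(M3)] $u'$ meets each of its rules of level $\le q$ at all
$n\le\ell_u$.
\ee
\end{defn}

There are only finitely many shadows of each length, and all of them are
$p$-states. If $u'$ is a $q$-move from $u$, then $u'\le_p u$, by (M1) and
(L1).

\begin{defn}
We define the \emph{guards} $\gamma_q^j$, $j\in\N$, by recursion on $q\in L$.
For $k$ with $q\in L_k$, a \emph{$(q,k)$-certificate} is a state $t$, of some
length $\ell>k$, such that:
\be
\item[(C1)] The set of variables of $t$ is $X_\ell$. Its rules are the guards
$\gamma_{q'}^\ell$ with $q'\in L_\ell$ and $q'<q$.
\item[(C2)] $\ell-1\in t(b_q)$, and all signals of $t$ at times $\ge k$ have
level $\le q$.
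\item[(C3)] For each shadow $u$ of length $k$ agreeing with $t$, there is a
$q$-move from $u$ which has length $\ell$ and agrees with $t$.
\ee
The guard $\gamma_q^j$ is the rule of level $q$ whose $n$-targets are all
$(q,k)$-certificates with $k\ge\max\{n,j\}$.
\end{defn}

By (C1), each guard has only countably many targets.

\begin{lem}\label{guards}
The guards are admissible.
\end{lem}
\begin{proof}
We use induction on $q\in L$. By the induction hypothesis, the targets of
$\gamma_q^j$ are $q$-states. Let $s$ be a $q$-state and $n\in\N$. By padding
$s$ and adding variables with empty values, we may assume that $k=\ell_s$ is
at least $\max\{n,j\}$, that $q\in L_k$, and that all variables in $X_k$ are
members of $s$.

Let $u_1,\dots,u_N$ be the shadows of length $k$ which agree with $s$.
Choose renamings $\varphi_1,\dots,\varphi_N$ which fix the shared variables,
and map the set of private variables onto pairwise disjoint sets containing no
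shared variables, no auxiliary variables, and no elements of $\supp(s)$.
This is possible, since each type and each level has uncountably many
variables. Then
$$s_0=s\cup\varphi_1u_1\cup\dots\cup\varphi_Nu_N$$
belongs to $\bbP$. By Lemma \ref{meet}, there is $s_1\le_q s_0$ which meets
each of its rules of level $\le q$ at all numbers $\le k$.

For $\nu=1,\dots,N$, let $E_\nu\sbst\supp(r)$ consist of the members of
$u_\nu$ and the elements of the supports of its rules of level $\le q$. Take
$\ell>\ell_{s_1}$ so large that the members of all the states
$(\varphi_\nu^{-1}s_1)\rest E_\nu$ belong to $S_\ell$. Pad these states to
length $\ell$, and denote the resulting shadows by $u'_\nu$.

We verify that $u'_\nu$ is a $q$-move from $u_\nu$. Each $s_0$-witness is a
$\varphi_\nu u_\nu$-witness. By Lemma \ref{basic}(3), $u'_\nu\le u_\nu$ with
witnesses $<q$. If $b$ is private, then $\varphi_\nu b$ is a member of $s_0$
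only when $b$ is a member of $u_\nu$. As $s_1\le_q s_0$, this gives the rest
of (M1). Condition (M2) holds by the definition of $E_\nu$. Each rule of
$u'_\nu$ of level $\le q$ has its support contained in $E_\nu$. Thus, (M3)
follows from the choice of $s_1$ and Lemma \ref{basic}(3).

Pad $s_1$ to length $\ell$. Add the missing variables of $X_\ell$ with empty
values, the guards listed in (C1), and the signal $(b_q,\ell-1)$. This gives a
state $s_2\le_q s_0$. Let $t$ be the restriction of $s_2$ to the members
listed in (C1). Then (C1) and (C2) hold. The shadows of length $k$ agreeing
with $t$ are $u_1,\dots,u_N$, and each $u'_\nu$ agrees with $t$. Thus, $t$ is
a $(q,k)$-certificate.

Finally, let $s_3=s_2\rest(\supp(s)\cup\supp(t))$. This is a $q$-state. By
Lemma \ref{basic}(3), $s_3\le t$, and $s_3\le s$ with witnesses $<q$. All
variables in $\supp(t)$ are shared or auxiliary, so the renamed private
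variables are not members of $s_3$. Hence each signal of $s_3$ which is not a
signal of $s$ is not a signal of $s_0$, and has level $\le q$. Therefore
$s_3\le_q s$, and $s_3$ meets $\gamma_q^j$ at $n$.
\end{proof}

\subsection{Following an extension by a shadow}
Let $m_0=\ell_r+1$. Define a state $t_{m_0}$ of length $m_0$ as follows. Its
set of variables is $X_{m_0}$, and its rules are $\gamma_q^{m_0}$,
$q\in L_{m_0}$. The shared variables of $r$ have the same values as in $r$,
the value of $b_p$ is $\{m_0-1\}$, and all other values are empty.

By Lemma \ref{guards}, $t_{m_0}\in\bbP$. As $H_{n_0}$ is predense, there are
$t^*\in H_{n_0}$ and $s\in\bbP$ extending both $t_{m_0}$ and $t^*$. Fix them.

\begin{lem}\label{follow}
There is a shadow $u\le_p r$ of length $\ell_s$ which agrees with $s$.
\end{lem}
\begin{proof}
A \emph{$q$-block} is an interval $[k,\ell)$, with $k\ge m_0$, such that $s$
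extends a $(q,k)$-certificate of length $\ell$. For $j\ge m_0$, say that $q$
is \emph{guarded from $j$} if $s$ extends a state of length $j$ having $c_q$
and $\gamma_q^j$ as members. We will use two observations.
\be
\item[(B1)] If $[k,\ell)$ is a $q$-block, $[k',\ell')$ is a $q'$-block, and
$k<\ell'\le\ell$, then $q'\le q$.
\item[(B2)] If $q$ is guarded from $j$, $[n,v]\in s(c_q)$, and $v\ge j$, then
there is a $q$-block $[k,\ell)$ with $\max\{n,j\}\le k<\ell\le v$.
\ee
For (B1), note that $b_{q'}\in X_\ell$ has a signal at time
$\ell'-1\in[k,\ell)$, and apply (C2). For (B2), a witness for $[n,v]$ belongs
to $z(c_q)\sbst Q_q$, so that (W3) applies to $\gamma_q^j$.

By induction on $m$, $m_0\le m\le\ell_s$, we define a shadow $u_m$ of length
$m$ and a state $t_m$ such that:
\be
\item[(I1)] $u_m\le_p r$, and $u_m$ agrees with $s$.
\item[(I2)] $s\le t_m$, the length $\ell$ of $t_m$ is at most $m$, the set of
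variables of $t_m$ is $X_\ell$, and the members of $u_m$ belong to $S_\ell$.
\item[(I3)] For each signal $(b,j)$ of $u_m$ with $b$ private, $t_m$ has a
variable $b_q$ such that $s(b_q)\cap[j,m)\neq\emptyset$, and either $q=p$ or
$\lev(b)\le q$.
\item[(I4)] For each rule $\rho$ of $u_m$ which has a ceiling $q$, there is
$j\le m$ such that $q$ is guarded from $j$, and for each $q$-block $[k,\ell)$
with $j\le k<\ell\le m$, $u_m$ meets $\rho$ at all $n\le k$.
\ee
Let $u_{m_0}$ be $r$, padded to length $m_0$. The state $t_{m_0}$ was defined
above. Here (I3) holds with $q=p$, and (I4) holds with $j=m_0$.
Now let $m>m_0$.

\smallskip
\emph{Case 1: There are $q$ and a $q$-block $[k,m)$ such that each other
$q$-block $[k',\ell')$ with $\ell'\le m$ has $k'<k$.}

Let $t_m$ be a $(q,k)$-certificate of length $m$ with $s\le t_m$. The shadow
$u_k$ agrees with $t_m$. By (C3), there is a $q$-move $u_m$ from $u_k$, of
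length $m$, which agrees with $t_m$. Then (I1) and (I2) hold. For the signals
of $u_k$, (I3) is inherited from step $k$. For the other private signals, it
holds by (M1), since $m-1\in s(b_q)$.

To prove (I4), let $\rho$ be a rule of $u_m$ with ceiling $q'$.

If $q'<q$, then $q'\in L_m$, and $t_m$ shows that $q'$ is guarded from $m$.
Take $j=m$. There are no blocks to consider.

Assume that $q'=q$. Then $u_k$ has a rule with ceiling $q$. Indeed, by (M2),
either $\rho$ is a rule of $u_k$, or $u_k$ has a rule $\rho_0$ with
$\lev(\rho)<\lev(\rho_0)\le q$, and then the ceiling of $\rho_0$ is $q$. Thus,
$q$ is guarded from some $j\le k$. Each $q$-block $[k',\ell')$ with
$\ell'\le m$ has $k'\le k$, and (M3) gives (I4).

Assume that $q'\not\le q$. Then $\lev(\rho)\not\le q$, and by (M2), $\rho$ is
a rule of $u_k$. By (B1), each $q'$-block $[k',\ell')$ with $\ell'\le m$ has
$\ell'\le k$. As $u_m\le u_k$, the number $j$ used at step $k$ still works.

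\smallskip
\emph{Case 2: Otherwise.}

Let $v=m-1$, $t_m=t_v$, and $\ell=\ell_{t_v}$. We continue $u_v$ to a shadow
$u_m$ with the same members. The shared variables take their values from $s$,
and the private signal variables have no signals at time $v$. It remains to
assign the windows $I=[n,v]$ to the private window variables.

If $I\notin s(i)$ for all shared window variables $i$ of $u_v$, then we assign
$I$ to no private variable. Otherwise, $I$ has a $t_v$-witness $\tau$, by
(I2). This point belongs to the type of a shared variable, and therefore
$\tau\notin Q_p$. Consider the set of all points of $\Pi$ which belong to
exactly the same sets as $\tau$, among the types of the shared window
variables of $u_v$ and the quadrants $Q_q$, $q\in L_\ell$. Let $\sigma\le\tau$
be a minimal element of this set. By (L2), $\sigma\in L$. For each private
window variable $i$ of $u_v$, put $I$ in $u_m(i)$ if and only if
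$\sigma\in z(i)$.

We verify the hypotheses of Lemma \ref{basic}(4) for $I$ and $\sigma$.
Condition (W1) is immediate. For (W2), assume that $u_m(b)$ meets $I$. If $b$
is shared, then $\lev(b)\in L_\ell$ and $\lev(b)\le\tau$, so that
$\lev(b)\le\sigma$. If $b$ is private, take $b_q$ as in (I3) for step $v$. As
$s(b_q)$ meets $I$, we have $q\le\tau$. Thus $q\neq p$, and therefore
$q\in L_\ell$ and $\lev(b)\le q\le\sigma$.

Let $\rho$ be a rule of $u_v$ of level $\le\sigma$. Since $\sigma\in L$,
$\rho$ has a ceiling $q\le\sigma$, and $q\in L_\ell$. Then
$\tau\in Q_q\sm Q_p$, and by (W1) for $t_v$, $I\in s(c_q)$. Take $j\le v$ as
in (I4) for $\rho$ at step $v$. By (B2), there is a $q$-block $[k,\ell')$ with
$\max\{n,j\}\le k<\ell'\le v$. By (I4), $u_v$ meets $\rho$ at $n$.

By Lemma \ref{basic}(4), $u_m\le u_v$, with witnesses in $L$. The new signals
are on shared variables, so their levels are in $L$, too. Thus,
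$u_m\le_p u_v$. Conditions (I1)--(I3) follow. Since Case 1 fails, for each
$q$-block $[k,m)$ there is a $q$-block $[k',\ell')$ with $k\le k'$ and
$\ell'\le v$. Consequently, (I4) is inherited from step $v$.

\smallskip
The shadow $u=u_{\ell_s}$ is as required.
\end{proof}

Take $u$ as in Lemma \ref{follow}. The common variables of $u$ and
$s\rest\supp(t^*)$ are shared, and thus these states have a union $s'$.
It is a $p$-state, and by Lemma \ref{basic},
$$s'\le s\rest\supp(t^*)\le t^*.$$
The states $s'$ and $u$ have the same length, and by (L1), each signal of $s'$
which is not a signal of $u$ has level $<p$. Hence $s'\le_p u\le_p r$.
Proposition \ref{key} is proved, and with it Theorems \ref{scale} and
\ref{main}.\hfill\qed

\section{Other factors and the size of the continuum}\label{other}

\begin{cor}\label{factors}
The following holds in each generic extension by $\bbP$. A box product of
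nonempty Hausdorff spaces, infinitely many of which contain a nontrivial
convergent sequence, is not normal. In particular, a box product of nonempty
metrizable spaces is normal if and only if all but finitely many of its
factors are discrete.
\end{cor}
\begin{proof}
A product as in the first assertion contains a closed copy of $\BoxN$. A box
product of metrizable spaces, all but finitely many of which are discrete, is
metrizable.
\end{proof}

\begin{cor}
Assume that ZFC is consistent, and let $X$ be $\cN$, the Cantor space,
$[0,1]$, or $\R$. The normality and the paracompactness of the box product of
countably many copies of $X$ are both independent of ZFC. So is Roitman's
principle $\Delta$.
\end{cor}
\begin{proof}
All of these assertions follow from the Continuum Hypothesis (Section
\ref{problem}). Each of them implies that $\BoxN$ is normal.
\end{proof}

By Theorem \ref{known}, if $\BoxN$ is not normal, then
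$\aleph_1\le\fb<\fd<\fc$. The least values allowed by these inequalities are
attained.

\begin{thm}
Assume that $2^{\aleph_2}=\aleph_3$. Then $\bbP$ forces that $\fb=\aleph_1$,
$\fd=\aleph_2$, and $\fc=\aleph_3$.
\end{thm}
\begin{proof}
For each $p\in\Pi$, the set $[f_{\{p\}}<f_\emptyset]$ is infinite, by Theorem
\ref{scale}(2). Let $d_p(n)$ be the value of $f_{\{p\}}$ at the first element
of this set which is $\ge n$. By Theorem \ref{scale}(1), each increasing
$a\in\NN$ is eventually dominated by some $d_p$. Thus, $\fd\le\aleph_2$.
Since $\bbP$ is ccc and $|\bbP|^{\aleph_0}\le 2^{\aleph_2}=\aleph_3$ in the
ground model, $\fc\le\aleph_3$ in the extension. Finally, $\fb<\fd<\fc$ by
Theorems \ref{main} and \ref{known}.
\end{proof}

\section{Some concluding remarks}

The two sides of the plank have different tasks. The side of length $\w_2$ is
long enough to diagonalize against all values of the function $F$, in Lemma
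\ref{baire}. The side of length $\w_1$ is short enough for a staircase to
traverse it while remaining bounded in the other coordinate. Theorem
\ref{insep} is a theorem of ZFC, and forcing is needed only to represent its
two families in the box product.

In our model $\Delta$, the paracompactness of $\BoxN$, and its normality all
fail. We do not know whether any two of these three statements are equivalent
in ZFC.

\end{document}
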